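# The integral homology of the braid groups of closed orientable surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $H_i(B_n(\Sigma_g);\mathbb Z)$ for all $i$, $n$ and $g\ge1$, where $B_n(\Sigma_g)$ is the space of $n$-element subsets of the closed orientable surface of genus $g$. The starting point is Tuffley's chain ring for the finite subset spaces of a graph.

## 1. Introduction

For $g\geq 1$ the space $B_n(\Sigma_g)$ classifies the $n$-strand braid group of $\Sigma_g$.

**Previous results.** The integral homology of unordered configuration spaces is known for the plane (Vainshtein [V]) and the sphere (Schiessl [Sc], after Salvatore [Sa]). For $g\ge1$ the following was known.

* The Betti numbers over $\mathbb F_2$ (Bödigheimer–Cohen–Taylor [BCT]) and over $\mathbb Q$ (Drummond-Cole–Knudsen [DK]), and integral tables for small $n$ (Napolitano [N]).
* For the *once-punctured* surface and odd $p$, the mod $p$ homology and the absence of $p^2$-torsion (Bianchi–Stavrou [BS]).
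* For the closed *torus* and odd $p$, results for $n\le 2p$. There is no $p$-torsion for $n\le p$ (Chen–Zhang [CZ]), nor for $n<2p$, and $H_{2p-2}(B_{2p})$ has $p$-torsion exactly when $p\ge5$ (Idrissi–Roca i Lucio [IR]).

The paper [IR] leaves open the full answer for $n=2p$, the existence of 3-torsion for the torus, larger $n$, and higher genus.

**New results.** We treat all $n$, all $g\ge1$ and all primes. Put
$$\mathcal P_p=\sum_{n,i}\dim H_i(B_n(\Sigma_g);\mathbb F_p)\,u^nt^i,$$
and let $\mathcal P_0$ be the rational series. Then $(\mathcal P_p-\mathcal P_0)/(1+t)$ counts the cyclic $p$-primary summands of integral homology. Since $\mathcal P_0$ and $\mathcal P_2$ are known, Theorems A–C determine every integral homology group.

**Theorem A.** *For odd $p$, the $p$-primary torsion of $H_*(B_n(\Sigma_g);\mathbb Z)$ is killed by $p$. The 2-primary torsion is killed by the largest power of 2 not exceeding $g+1$, and this is sharp for $n\ge g+1$.*

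### Odd primes

Fix an odd prime $p$. Take letters $\alpha_0<\tau_0<\alpha_1<\tau_1<\cdots$ of weights $w(\alpha_s)=2p^s$ and $w(\tau_s)=p^{s+1}$. For a word $\mu$ of length $|\mu|$, put $\operatorname{cost}\mu=w(\mu)-|\mu|$.

A *monomial* is a nondecreasing word containing each $\alpha_s$ at most once and each $\tau_s$ an even number of times. Its *prefix* is its longest initial subword of cost at most $g$. Let $b(\mu)$ be the length of the prefix. Call $\mu$ *tight* if it does not contain $\alpha_0$ and its prefix has cost exactly $g$.

Write $\gamma_s=\tau_s^2$, and define an algebra and its Poincaré series by
$$Q_s=\mathbb F_p[\gamma_s,\gamma_{s+1},\dots]\otimes\Lambda[\alpha_{s+1},\alpha_{s+2},\dots],\qquad \mathsf Q_s=\prod_{i>s}\frac{1+hx^{2p^i}}{1-h^2x^{2p^i}}.$$
There are finitely many prefixes $\pi$. The monomials with prefix $\pi$ form a basis of
$$\pi Q_s,\qquad \pi\Lambda[\alpha_s]Q_s,\qquad\text{or}\qquad \pi\tau_sQ_s \tag{1}$$
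for some $s$. The last case occurs when $\pi$ ends in an odd power of $\tau_s$. Otherwise the remaining letters range over those that may follow $\pi$ and cost more than $g-\operatorname{cost}\pi$.

For $N\geq 1$ with base-$p$ expansion $\sum_{i\le s}N_ip^i$, $N_s\ne0$, put $s(N)=s$ and
$$\phi_N(x)=x^{N_sp^s}\prod_{i<s,\ N_i\ne0}(x^{N_ip^i}+x^{-N_ip^i}).$$
Define integers $n_N$ by the unitriangular expansion
$$(x-x^{-1})(x+2+x^{-1})^g=\sum_{N\le g+1}n_N\big(\phi_N(x)-\phi_N(x^{-1})\big).$$
Set
$$\mathsf E_1=\frac{x}{(1-z)^{2g}}\sum_Nn_N\big(\phi_N(x^{-1})+h\phi_N(x)\big)\mathsf Q_{s(N)},\qquad \mathsf E_\infty=\sum_\mu z^{b(\mu)}h^{|\mu|-b(\mu)}x^{w(\mu)-g-b(\mu)}.$$
Collecting terms by (1) gives a finite expansion
$$(\mathsf E_1-\mathsf E_\infty)|_{z=-x}=x^2\sum_s\big(f_s(x)+h\tilde f_s(x)\big)\mathsf Q_s .$$
With $K^-_{-1}=0$, define
$$K_s^-(-x)=\frac{\sum_{r\le s}(\tilde f_r-f_r)}{x^{p^{s+1}}-x^{-p^{s+1}}},\qquad K_s^+(-x)=f_s-x^{-p^{s+1}}K_s^-(-x)+x^{-p^s}K^-_{s-1}(-x), \tag{2}$$
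$$\mathsf E_2=\mathsf E_\infty+(z^2+hx^2)\sum_s\big(K_s^+(z)+hx^{p^{s+1}}K_s^-(z)\big)\mathsf Q_s. \tag{3}$$

**Theorem B.** *After substituting $x=ut$, $h=t^{-1}$ and $z=u^2t^2$,*
$$\mathcal P_p=(ut)^g\,\frac{(1+u^2t^3)\mathsf E_1+ut(1+t)\mathsf E_2}{(1-u)(1+ut)}-ut(1+t)(\Delta_1+\Delta_2).$$
*Here*
$$\Delta_1=\Big(\frac1{1-u}-\frac1{1-u^p}\Big)\sum_{\mu\ \mathrm{tight}}u^{w(\mu)}t^{\operatorname{cost}\mu}(ut^2)^{b(\mu)},$$
*and $\Delta_2=0$ unless $p=3$ and $g$ is odd, in which case*
$$\Delta_2=\frac{u^4t\,(ut^2)^{(g+1)/2}(u^6t^4)^{\lceil (g-1)/4\rceil}}{1-u^3}\,\mathsf Q_0.$$

### The prime 2

Let $[k]$ be the class of the 2-primary part of $\mathbb Z/k$ in the Grothendieck group of finite abelian groups under direct sum. Put
$$\rho_0(r)=\binom{2g}r,\qquad \rho_b(r)=\sum_{i\ge b}(-1)^{i-b}\binom{2g}{r-i}\binom{2g+i-1}{i}\quad(b\ge1),$$
$$G_{b,r}=\begin{cases}\sum_{k\ge1}\big(\rho_b(r+2k-2)-\rho_b(r+2k)\big)[k],& r>g+b,\\[2pt] \sum_{k\ge1}\big(\rho_b(r-2k)-\rho_b(r-2k-2)\big)[k]+\epsilon_{b,r},& r\le g+b.\end{cases}$$
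Here $\epsilon_{0,r}=0$, and for $b\ge1$ we set $\epsilon_{b,r}=\sum_\lambda([k']-[k])$. The sum is over partitions $\lambda$ into $b$ powers of 2, with largest part $M$ say, such that $k=r/2-|\lambda|$ is an integer $\ge M$. We put $k'=k-M$ if $k>M$, and $k'=2M$ if $k=M$.

**Theorem C.** *For $a\ge1$, the number of summands $\mathbb Z/2^{a+1}$ in $H_i(B_n(\Sigma_g);\mathbb Z)$ is the coefficient of $[2^a]u^nt^i$ in*
$$\frac1{1-u}\sum_r(ut)^r\Big(t^{-1}G_{0,r}+\sum_{b\ge1}(ut)^{b+1}G_{b,r}+t^{-1}\sum_{b\ge2}(ut)^{b-1}G_{b,r}\Big).$$

**Corollary D.** *If $p\ge\max(5,g+2)$, then $\mathcal P_p=\mathsf Q_0\mathcal P_0$. For the torus,*
$$\mathcal P_3=\mathsf Q_0\Big(\mathcal P_0-\frac{u^6t^4(1+t)}{1-u^3}\Big).$$

Thus for $p\ge5$ the $p$-torsion of $H_*(B_{2p}(\Sigma_1))$ is a single $\mathbb Z/p$, in degree $2p-2$. The torus first has 3-torsion at $n=7$, namely $\mathbb Z/3$, $(\mathbb Z/3)^2$, $\mathbb Z/3$ in degrees $4,5,6$. As a check, the formulas recover Napolitano's group $H^5(B_6(\Sigma_1))=\mathbb Z^9\oplus(\mathbb Z/2)^8$.

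**Method.** Tuffley [T] made the cells of the finite subset spaces of a graph into a ring under union, on which graph maps act by ring homomorphisms. The vertex-free part of this ring also underlies the bar complex of [BS]. We keep the cells containing the vertex, and Tuffley's boundary map then becomes a Koszul differential. The main work is to compute the effect of this differential on Ext over a divided power algebra.

## 2. A model from the chain ring

For a finite complex $Y$, let $\exp_nY$ be the space of nonempty subsets of size at most $n$. The one-point compactification $B_n(Y)^+$ equals $\exp_nY/\exp_{n-1}Y$, so it is functorial for all maps. Union makes $\mathcal B(Y)=\bigvee_{n\ge0}B_n(Y)^+$ a commutative monoid in based spaces. Poincaré duality gives
$$H_i(B_n(\Sigma_g))=\tilde H^{2n-i}(B_n(\Sigma_g)^+).$$

Let $W$ be a wedge of $2g$ circles with vertex $v$. By [T, Lemma 1 and §3.2], the reduced cellular chains of $\mathcal B(W)$ form the differential graded ring
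$$\mathcal T(W)=\mathbb Z[v]/(v^2)\otimes\Lambda[a_1,\dots,a_{2g}]\otimes\Gamma[\bar a_1,\dots,\bar a_{2g}],\qquad d\bar a_i^{[k]}=-2va_i\bar a_i^{[k-1]}.$$
Here $\Gamma[\,\cdot\,]$ denotes divided powers, and $a_i$ and $\bar a_i^{[k]}$ are the cells of $1$ and $2k$ points on the $i$th edge.

Based maps induce ring homomorphisms. By the formula at the end of [T, §3.3], the attaching map $S^1\to W$ of $\Sigma_g$ induces
$$a\mapsto0,\qquad \bar a^{[k]}\mapsto2^k\omega^{[k]},\qquad \omega=\sum_i a_{2i-1}a_{2i}.$$

Write $\Lambda=\Lambda[a_1,\dots,a_{2g}]$. Let $X_b$ be $\Lambda$ tensored with the divided powers of total exponent $b$ in the $\bar a_i$, and put $D=\sum a_i\,\partial/\partial\bar a_i$. Then $(X,D)$ is the Koszul resolution of $\mathbb Z$ over $\Lambda$.

Let $U=\mathbb Z[v]/(v^2)\otimes\Gamma[e]$ and $\Gamma=\Gamma[y]$. The pairs (number of points, dimension) of $v,a_i,\bar a_i,e,y$ are $(1,0),(1,1),(2,2),(1,2),(2,2)$.

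**Proposition 2.1.** *The reduced chains of $\mathcal B(\Sigma_g)$ are quasi-isomorphic to $\mathcal N\otimes^L_\Gamma\mathbb Z$. Here $\mathcal N=X\otimes U$ has differential $-2vD$, and $y^{[k]}$ acts by $2^k(\omega^{[k]}+ve\,\omega^{[k-1]})$.*

*Proof.* The surface is the double mapping cylinder of $W\leftarrow S^1\to *$, that is, the realization of the simplicial space $[q]\mapsto W\sqcup(S^1)^{\sqcup q}\sqcup *$. The functor $\mathcal B$ is built from finite products and colimits, so it commutes with realization. It takes disjoint unions to smash products.

Hence $\mathcal B(\Sigma_g)$ is a two-sided bar construction with cellular structure maps. Its chains compute $\mathcal T(W)\otimes^L_{\mathcal T(S^1)}\mathbb Z[v]/(v^2)$.

Let $\mathcal A=\mathcal T(S^1)\otimes\Gamma[e]$, with $de^{[j]}=ae^{[j-1]}$. The elements $y^{[k]}=\bar a^{[k]}+2ve\,\bar a^{[k-1]}$ are cycles spanning a copy of $\Gamma$, and
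$$\mathcal A=\mathbb Z[v]/(v^2)\otimes(\Lambda[a]\otimes\Gamma[e])\otimes\Gamma .$$
The middle factor has homology $\mathbb Z$. So for any free $\Gamma$-resolution $\mathbb P$ of $\mathbb Z$, the complex $\mathcal A\otimes_\Gamma\mathbb P$ is a semifree $\mathcal T(S^1)$-resolution of $\mathbb Z[v]/(v^2)$. Tensoring it with $\mathcal T(W)$ gives $\mathcal N\otimes_\Gamma\mathbb P$. ∎

### The model with 2 inverted

Let $y^{[k]}$ act on $X$ by $\omega^{[k]}$. Let $C$ be the total cobar complex computing hyper-$\operatorname{Ext}_\Gamma(X,\mathbb Z[1/2])$. Filter it by the subcomplexes $F^b$ of cochains supported on $X_{\ge b}$, and put $I_b=F^b/F^{b+2}$ for $b\geq-1$. Multiplication by the cobar cocycle $\theta$ dual to $y$ induces maps $\Theta:I_b\to I_{b-1}$.

After rescaling, $\mathcal N$ has differential $vD$ and $y$ acts by $\omega+ve$. Write $\mathcal N\otimes^L_\Gamma\mathbb Z=\mathcal N\otimes^L_{U\otimes\Gamma}U$, and replace $y^{[k]}$ by $y^{[k]}-ve\,y^{[k-1]}$. The new $y$ acts on $\mathcal N$ by $\omega$ and on $U$ by $-ve$.

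Now take the bar complex relative to $U$ and dualize. The dual of $\Gamma[e]$ has basis $\sigma^j$, and $e$ acts as $d/d\sigma$. Therefore $\bigoplus_nH_*(B_n(\Sigma_g);\mathbb Z[1/2])$ is the cohomology of
$$\Omega=\bigoplus_{b\ge-1,\ j\ge0}I_b\,\sigma^j,\qquad\text{with differential }\ \partial+\Theta\,\frac d{d\sigma}. \tag{4}$$

Give $\Lambda^i$ weight $m=i-g$ and $y$ weight 2. An Ext class has the weight of the Tor class dual to it. Consider a class of weight $m$ in $\operatorname{Ext}^q(X_b)$, multiplied by $\sigma^j$. In the subcomplex $F^b/F^{b+1}$ of $I_{b-1}$ it has
$$(n,i)=(g+m+2b+j,\ g+m+2b-q). \tag{5}$$
In the quotient $F^b/F^{b+1}$ of $I_b$, add $(1,2)$.

## 3. Tilting modules

In §§3–5 the coefficients are $\Bbbk=\mathbb F_p$, with $p$ odd. Put $y_s=y^{[p^s]}$, $\Gamma_s=\Bbbk[y_s]/(y_s^p)$ and $\Gamma^s=\bigotimes_{i\ge s}\Gamma_i$. Then $\Gamma=\Gamma^0$, and
$$R^s:=\operatorname{Ext}_{\Gamma^s}(\Bbbk,\Bbbk)=\Lambda[\alpha_s]\otimes Q_s .$$
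The monomials $\mu$, in degree $|\mu|$ and weight $w(\mu)$, are a basis of $R=R^0$. We have $\alpha_0=[\theta]$.

An $SL_2$-module is a graded $\Gamma$-module via the divided raising operators. If $V$ is the standard module, then $\Lambda=(V\oplus\Bbbk^2)^{\otimes g}$. Let $T_N$ be the indecomposable tilting module of highest weight $N-1$. Write $[s]$ for Frobenius twist and $\langle c\rangle$ for a weight shift. We use these standard facts ([Do]; [J, II.2 and II.E]).

* In any characteristic, $V^{\otimes k}$ is a sum of modules $T_N$ and is filtered by Weyl modules.
* $T_N=\operatorname{Sym}^{N-1}V$ for $N\le p$.
* $T_{pa+r}=T_{p+r}\otimes T_a^{[1]}$ for $a\ge1$ and $0\le r<p$. The module $T_{p+r}$ is $\Gamma_0$-free, on generators of weights $1-p\pm r$ (one generator if $r=0$).
* A vector of weight $k\geq0$ killed by all raising operators generates a quotient of the Weyl module of highest weight $k$.

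By the last fact with $k=0$, graded $\Gamma$-maps between $SL_2$-modules are $SL_2$-maps. So $T_N$ is indecomposable as a graded $\Gamma$-module. With $k=1$ we get, for $SL_2$-modules $L$ and $M$:

**(E)** Every graded $\Gamma$-map $L\langle1\rangle\to M$ extends to $V\otimes L$. Every graded $\Gamma$-map $M\to L\langle-1\rangle$ lifts to $V\otimes L$.

Since $2r<2p$, the algebra $\Gamma^1$ acts trivially on $T_{p+r}/y$. Hence
$$T_{pa+r}/y\,T_{pa+r}=\bigoplus_\pm T_a^{[1]}\langle1-p\pm r\rangle, \tag{6}$$
with one summand if $r=0$.

By induction on $N$, the character of $T_N$ is $(\phi_N(x)-\phi_N(x^{-1}))/(x-x^{-1})$, so $\Lambda=\bigoplus T_N^{\oplus n_N}$. By the same induction, $\operatorname{Ext}_\Gamma(T_N,\Bbbk)$ is free over $Q_{s(N)}$ on generators of degrees 0 and 1. Its series, with $h$ recording degree and $x$ weight, is
$$x\big(\phi_N(x^{-1})+h\phi_N(x)\big)\mathsf Q_{s(N)}. \tag{7}$$
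The base case $N<p$ is the periodic resolution of $\Bbbk[y]/y^N$ together with the Künneth formula. This much is a form of the punctured computation of [BS].

The weights in (7) satisfy $m-1\equiv\pm N\pmod p$, and $\alpha_0$ raises $m$ by 2. Therefore
$$\alpha_0\text{ kills all classes of weight }m\not\equiv0\ (\mathrm{mod}\ p)\text{ in }\operatorname{Ext}_\Gamma(X_b,\Bbbk). \tag{8}$$

Call a graded $\Gamma^s$-module *$s$-admissible* if it is a finite sum of modules $T_N^{[s]}\langle c\rangle$ with $-2p^s<c<0$. By Krull–Schmidt, direct summands of such modules are $s$-admissible. We write $\kappa$ for their weights.

**Lemma 3.1.** *Let $M$ be $s$-admissible and $P=p^{s+1}$.*

1. *$M/y_sM$ is $(s+1)$-admissible.*
2. *The Tate group $\widehat{\operatorname{Ext}}{}^q_{\Gamma_s}(M,\Bbbk)$ lies in weights $(q-1)P<\kappa<qP$.*
3. *$\operatorname{Ext}^q_{\Gamma^s}(M,\Bbbk)$ has $\kappa<0$ if $q=0$, and $\kappa>(q-1)P$ if $q\ge1$.*
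4. *There is a natural exact sequence of $R^{s+1}$-modules*
$$0\to\operatorname{Ext}_{\Gamma^{s+1}}(M/y_sM,\Bbbk)\to\operatorname{Ext}_{\Gamma^s}(M,\Bbbk)\to\operatorname{Ext}^{\ge1}_{\Gamma_s}(M,\Bbbk)\otimes R^{s+1}\to0.$$

*Proof.* A summand with $N\ge p$ is $\Gamma_s$-free. For it the Tate groups vanish and the first map in part 4 is an isomorphism. Parts 1 and 3 follow from (6) and induction on $N$.

A summand with $N<p$ is $\Bbbk[y_s]/y_s^N$ with trivial $\Gamma^{s+1}$-action. Its Tate groups are one-dimensional, of weight
$$c+p^s-Np^s+qP\quad(q\text{ even}),\qquad c+p^s+Np^s+(q-1)P\quad(q\text{ odd}). \tag{9}$$
All four statements follow from (9) and the Künneth formula.

For naturality, both the cokernel of inflation and $\operatorname{Ext}^{\ge1}_{\Gamma_s}$ vanish on summands with $N\ge p$. So they see only the components of a map between summands with $N<p$, and there the Künneth formula is natural. ∎

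## 4. The spectral sequence of the Koszul resolution

The filtration of $C$ gives a spectral sequence
$$E_1^{b,q}=\operatorname{Ext}^q_\Gamma(X_b,\Bbbk)\Longrightarrow R .$$
Its differentials preserve $m+b$. We record tridegrees by $z^bh^qx^m$. By (7), the series of $E_1$ is $\mathsf E_1$.

**Theorem 4.1.**

1. *$E_3=E_\infty$, and $F^bR$ is spanned by the monomials with $b(\mu)\ge b$.*
2. *$K=\operatorname{im}d_2$ has a finite filtration $K=K^{(0)}\supset K^{(1)}\supset\cdots\supset 0$, in which $K^{(s)}$ is an $R^s$-module and $K^{(s+1)}$ is its $\gamma_s$-power torsion. The quotient $K^{(s)}/K^{(s+1)}$ is free over $Q_s$ on generators with $(q,m)=(0,0)$ or $(1,p^{s+1})$.*

*Proof.* Regrade $X_b$ by $\nu=m+b-1$, so that $D$ preserves weight. In column $b$ write $\kappa=\nu-b=m-1$.

Call a complex $(Y_b)_{b\ge0}$ of graded $\Gamma^s$-modules *good of level $s$* if:

* in the grading $\kappa$, each $Y_b$ is $s$-admissible, with $|\kappa+1|\le g$;
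* in the derived category, $Y$ is a sum of copies of $\Bbbk$, one in degree $|\pi|$ and weight $w(\pi)-g-1$ for each monomial $\pi$ of cost $\le g$ in the letters of index $<s$.

The complex $X$ is good of level 0. For good $Y$, let $C(Y)$ be the filtered cobar complex over $\Gamma^s$, and $E(Y)$ its spectral sequence. Both are finite-dimensional in each weight.

We prove by descending induction on $s$ that $E_3(Y)=E_\infty(Y)$ has series $\mathsf E_\infty$, and that $\operatorname{im}d_2$ has a filtration as in part 2 starting at $K^{(s)}$.

If $p^s>g$, then $\Gamma^s$ acts trivially on $Y$, so $E_2=E_\infty=H(Y)^*\otimes R^s$. All letters of index $\ge s$ cost more than $g$, and the claim follows. For the inductive step put $P=p^{s+1}$.

**Step 1: splitting off three-term complexes.** Consider the Tate spectral sequence $\hat E_1^{b,q}=\widehat{\operatorname{Ext}}{}^q_{\Gamma_s}(Y_b,\Bbbk)$. Its double complex, formed with the periodic resolution, is finite in each weight $\nu$ and total degree $d=b+q$. By Lemma 3.1(2), a nonzero entry satisfies
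$$(q-1)(P-1)<\nu-d+1\le q(P-1). \tag{10}$$
So $\nu$ and $d$ determine $q$. The only possible higher differentials are
$$d_2:\hat E_2^{j-1,q+1}\to\hat E_2^{j+1,q}\qquad\text{with }\nu-j=qP .$$

Suppose such a differential is nonzero on a class $\xi$. Put $L=T_1^{[s]}$ if $q$ is even and $L=T_{p-1}^{[s]}$ if $q$ is odd. By (9), the target comes only from summands $L\langle j\rangle$ of $Y_{j+1}$, and the source only from summands $L\langle j-2p^s\rangle$ of $Y_{j-1}$.

Choose $f:L\langle j\rangle\to Y_{j+1}$ with $f^*d_2\xi\ne0$. Choose $f':Y_{j-1}\to L\langle j-2p^s\rangle$ pulling a generator back to $\xi$. Consider the exact complex in degrees $j+1,j,j-1$
$$Z:\quad L\langle j\rangle\to(V^{[s]}\otimes L)\langle j-p^s\rangle\to L\langle j-2p^s\rangle .$$

The summands of $Y_j$ whose weights are congruent to $j$ modulo $p^s$ all have shift $j-p^s$. So by (E), the composite of $f$ with the differential of $Y$ extends over the middle term of $Z$. Exactness of $Z$ then extends $f$ to a chain map $Z\to Y$. Dually, $f'$ extends to a chain map $Y\to Z$.

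By naturality of $d_2$, the composite $Z\to Z$ is nonzero on both end terms. It is a scalar on each of them, hence an isomorphism by the five lemma. Thus $Z$ is a direct summand of $Y$.

The algebra $\Gamma^{s+1}$ acts trivially on $Z$. The differential $d_2$ of $E(Z)$ is therefore inverse to the connecting map $\operatorname{Ext}^q_{\Gamma_s}(L,\Bbbk)\to\operatorname{Ext}^{q+1}_{\Gamma_s}(L,\Bbbk)$, where that map is nonzero, tensored with $R^{s+1}$. By (9) and periodicity, it is nonzero exactly for $q$ of the parity above. So $\operatorname{im}d_2$ in $E(Z)$ is $Q_s$-free on one generator, with $(q,m)=(0,0)$ or $(1,P)$. Also $E_3(Z)=0$.

Split off such summands for $j=1,2,\dots$ in turn. There are finitely many for each $j$, and they will contribute $K^{(s)}/K^{(s+1)}$. The complement is still good. We may therefore assume $\hat E_2=\hat E_\infty$.

**Step 2: $Y'=Y/y_sY$ is good of level $s+1$.** Compare the ordinary spectral sequence over $\Gamma_s$ with the Tate one. Their second pages agree in the rows $q\ge1$.

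The ordinary abutment has basis $\pi\chi$, with $\chi$ a monomial in $\alpha_s,\gamma_s$. The Tate abutment also allows negative powers of $\gamma_s$. The class $\pi\chi$ has
$$\nu-d+1=\operatorname{cost}(\pi\chi)-g .$$
By (10), the rows $q\ge1$ occupy exactly the bidegrees where this number is positive. In those bidegrees the two abutments agree, because $\operatorname{cost}\pi\le g$.

In such a bidegree the Tate abutment lies in a single filtration $b<d$. Hence $F^d$ of the ordinary abutment vanishes, and that abutment lies entirely in the row $q$ given by (10). Comparing dimensions, no higher differential leaves a row $q\ge1$. So the ordinary spectral sequence degenerates at its second page.

Its row 0 is $H(Y')^*$, which therefore corresponds to the $\pi\chi$ of cost at most $g$. Since $\Gamma^s=\Gamma_s\otimes\Gamma^{s+1}$, the complex $Y\otimes^L_{\Gamma_s}\Bbbk$ is a sum of shifted trivial $\Gamma^{s+1}$-modules, indexed by all $\pi\chi$. The sum of those of cost at most $g$ maps quasi-isomorphically to $Y'$. With Lemma 3.1(1), this shows that $Y'$ is good.

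Now suppose $\operatorname{cost}(\pi\chi)>g$. Each $\tau_s$ costs $P-1$, and $\alpha_s$ costs at most $P-1$. So the $q$ in (10) is the number of final letters of $\pi\chi$ that must be deleted to reach cost at most $g$. Thus $\pi\chi$ lies in column $b(\pi\chi)$. Appending letters of index $>s$ does not change $b(\pi\chi)$.

**Step 3: comparison of levels.** Inflation embeds $C(Y')$ in $C(Y)$. Let $C''$ be the quotient. By Lemma 3.1(4), the first pages of these three complexes form a short exact sequence, and
$$E_2(C'')=\hat E_2^{*,\ge1}\otimes R^{s+1}.$$
By Step 2, in each weight
$$\dim E_2(C'')=\dim H(C(Y))-\dim H(C(Y')).$$
The long exact sequence shows that the right side is at most $\dim H(C'')$. Hence $E(C'')$ degenerates at $E_2$, and $H(C(Y'))\to H(C(Y))$ is injective.

We claim that the connecting map $\delta:E_2^{b,q}(C'')\to E_2^{b+1,q}(Y')$ vanishes. It is $R^{s+1}$-linear, so it suffices to consider $\xi\in\hat E_2^{b,q}$. Then $\delta\xi$ has $\kappa<qP$.

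If $q\ge2$, Lemma 3.1(3) at level $s+1$ requires $\kappa>(q-1)pP\ge qP$. So $\delta\xi=0$.

If $q=1$, represent $\xi$ by a cocycle of $F^bC''$. Lift it to $F^bC(Y)$, with leading term a cocycle in the associated graded. The coboundary of the lift is a cocycle of $F^{b+1}C(Y')$ representing $\delta\xi$. It is zero in $H(C(Y'))$, by injectivity. Since $E_3(Y')=E_\infty(Y')$, we get $\delta\xi\in\operatorname{im}d_2$. By induction, nonzero classes of $\operatorname{im}d_2$ in row 1 have $m\ge pP$. So again $\delta\xi=0$.

Thus $0\to E_2(Y')\to E_2(Y)\to E_2(C'')\to0$ is exact, and $d_2$ has at least the same rank for $Y$ as for $Y'$. In each weight this gives
$$\dim E_3(Y)\le\dim E_3(Y')+\dim E_2(C'')=\dim H(C(Y)).$$
Equality must hold. So $E_3(Y)=E_\infty(Y)$, and the two images of $d_2$ coincide. The series of $E_\infty(Y)$ is the sum of those of $E_\infty(Y')$ and $E_2(C'')$.

Here the inductive assertion about $E_\infty$ is understood with the sum defining $\mathsf E_\infty$ restricted to the monomials in the abutment: those whose subword of letters of index $<s$ costs at most $g$. At level 0 this is no restriction. By Step 2, $E_2(C'')$ supplies exactly the monomials allowed at level $s$ but not at level $s+1$, each in column $b(\mu)$.

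Finally, $\gamma_s$ raises $(q,\kappa)$ by $(2,2P)$, while the common image of $d_2$ satisfies $\kappa>(q-1)pP$ for $q\geq1$. So $\gamma_s$ acts locally nilpotently on it. This completes the induction.

**Step 4: the filtration is monomial.** We now know the dimensions of $F^bR$, so it suffices to show $\mu\in F^{b(\mu)}R$.

The complex $X$ for genus $g+g'$ is the tensor product of those for $g$ and $g'$, over the Hopf algebra $\Gamma$. Writing the genus as a subscript, cup products therefore satisfy
$$F^b_gR\cdot F^{b'}_{g'}R\subset F^{b+b'}_{g+g'}R .$$
Each of $\alpha_s,\gamma_s$ spans its bidegree in $R$. So the dimension count gives
$$\alpha_s\in F^1_{2p^s-1},\qquad \gamma_s\in F^1_{p^{s+1}-1},\qquad \gamma_s\in F^2_{2(p^{s+1}-1)} .$$
Multiplying these along the prefix of $\mu$ proves the claim. ∎

Since $E_3=E_\infty$, we have the following property.

**(S)** Every coboundary lying in $F^{b+2}$ is the coboundary of an element of $F^b$.

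**Corollary 4.2.** *The series of $E_2$ is $\mathsf E_2$.*

*Proof.* Theorem 4.1 gives a formula of the shape (3), with finitely many unknown series $K_s^\pm$. The differential $d_1$ multiplies tridegrees by $z/x$, so the series of $E_1$ and $E_2$ agree at $z=-x$. Hence
$$\sum_s(f_s+h\tilde f_s)\mathsf Q_s=(1+h)\sum_s\big(K_s^+(-x)+hx^{p^{s+1}}K_s^-(-x)\big)\mathsf Q_s .$$

Finite expansions of the form on the left, with coefficients in $\mathbb Q((x))$, are unique. Indeed, divide a relation by $\mathsf Q_S$ with $S$ large. Its lowest nonzero term has a pole at one of $h=\pm x^{-p^{s+1}}$, and no later term does.

Now use $h^2x^{2p^{s+1}}\mathsf Q_s=\mathsf Q_s-(1+hx^{2p^{s+1}})\mathsf Q_{s+1}$ and compare coefficients. With all $K$'s evaluated at $-x$,
$$f_s=K_s^++x^{-p^{s+1}}K_s^--x^{-p^s}K_{s-1}^-,\qquad \tilde f_s=K_s^++x^{p^{s+1}}K_s^--x^{p^s}K_{s-1}^- .$$
Subtracting and telescoping gives (2). ∎

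## 5. Proof of Theorem B

Filter $\Omega$ by powers of $\sigma$. The resulting spectral sequence has first page $\mathcal E_1=\bigoplus H(I_b)\sigma^j$. Call its differentials $\delta_r$.

The group $H(I_b)$ is an extension of $\ker d_1$ in column $b$ by $\operatorname{coker}d_1$ in column $b+1$. In the grading (5), $d_1$ has degree $ut$. Its coimage has series $\mathsf c=(ut)^g(\mathsf E_1-\mathsf E_2)/(1+ut)$. Hence $\mathcal E_1$ has series
$$\frac{(1+ut^2)(ut)^g\mathsf E_1-ut(1+t)\mathsf c}{1-u}.$$
This is the first term in Theorem B. It remains to find the $\delta_r$.

Let $\xi$ be a cocycle of $I_b$, of weight $m$ in column $b$. If $m\not\equiv0\pmod p$, then (8) gives $\Theta\xi=\partial f$ with $f\in F^b/F^{b+1}\subset I_{b-1}$. Such an $f$ has $\Theta f=0$, so all $\delta_r$ vanish on $\xi\sigma^j$. Assume from now on that $m\equiv0$.

**The first differential.** By Theorem 4.1(2), nonzero differentials $d_2$ go from weights $m\equiv2$ to weights $m\equiv0$. Therefore $\delta_1$ is $j$ times the composite
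$$H(I_b)\twoheadrightarrow E_\infty^b\xrightarrow{\ \alpha_0\ }E_\infty^b\hookrightarrow H(I_{b-1}).$$
By Theorem 4.1(1), the middle map is nonzero on a monomial $\mu$ exactly when $\mu\in Q_0$ and $b(\alpha_0\mu)=b(\mu)$. Since $\alpha_0$ costs 1, this says that $\mu$ is tight.

So $\delta_1$ cancels one pair for each tight $\mu$ and each $j$ prime to $p$. By (5), these pairs have series $ut(1+t)\Delta_1$.

If $\Theta\xi=\partial f$ in $I_{b-1}$, then the leading term of $f$ has weight $m\equiv3$. For $p\ge5$, (8) gives $\Theta f=\partial f'$ with $\Theta f'=0$. So there are no further differentials.

**The second differential for $p=3$.** Here $\Omega$ splits into blocks of three consecutive powers of $\sigma$. Only $\delta_2$ remains, and only for $j\equiv2\pmod 3$.

Classes from $F^{b+1}/F^{b+2}$ are killed by $\Theta$, and $m\equiv0$. So we may take $\xi$ to be a cocycle of $F^b$. If $\delta_1(\xi\sigma^j)=0$, then
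$$\theta\xi=\xi'+\partial f,\qquad \xi'\in F^{b+1},\quad f\in F^{b-1}.$$
Up to a unit, $\delta_2(\xi\sigma^j)$ is represented by $\theta f$ modulo $F^b$.

Let $\eta$ be the cobar 1-cochain with $\partial\eta=\theta^2$. Then $\theta\eta+\eta\theta$ represents $\pm\gamma_0$: it is a nonzero cocycle, and the only 1-cochain of its weight is a cocycle.

We have $\partial(\theta f+\eta\xi)=\theta\xi'$. The leading term of $\xi'$ has $m\equiv1$, so (8) and (S) give $\theta\xi'=\partial f'$ with $f'\in F^b$. Hence the value of $\delta_2$ is the class in $E_\infty^{b-1}\subset H(I_{b-2})$ of the cocycle
$$\theta f+\eta\xi-f'.$$

Let $w$ be the weight of $[\xi]$ in $R$. It is even, and $R$ is nonzero only in weights $0,2$ modulo 6.

* If $w\equiv0$, the cocycle has weight $w+4\equiv 4$, so its class is zero.
* If $w\equiv4$, then $\xi=\partial\psi$ with $\psi\in F^{b-2}$, by (S). By (8) we may choose $f\in F^{b-1}$ differing from $-\theta\psi$ by a coboundary, and $\xi'=f'=0$. Then $\theta f+\eta\xi$ differs from $-\partial(\eta\psi)$ by a coboundary, so its class is zero.
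* If $w\equiv2$, then $[\xi]=\alpha_0r$ with $r\in Q_0$. Now $\theta\xi$ is a coboundary, so by (S) we may take $\xi'=f'=0$. The cocycle represents the Massey product $\langle\alpha_0,\alpha_0,\alpha_0r\rangle=\pm\gamma_0r$, which has no indeterminacy in this weight.

So $\delta_2$ sends $\alpha_0\mu$, in column $b=b(\alpha_0\mu)$, to $\pm\gamma_0\mu$ in column $b-1$. This is nonzero exactly when $b(\gamma_0\mu)=b-1$.

The first $b-1$ letters of $\mu$ cost at most $g-1$. If one of them is not $\tau_0$, it costs at least 5, and replacing it by $\tau_0\tau_0$ shows $b(\gamma_0\mu)\ge b$. If all of them are $\tau_0$, then $2(b-1)\le g-1$, and $b(\gamma_0\mu)<b$ exactly when $2b>g$.

The condition is therefore that $g=2b-1$ and $\mu\in\gamma_0^\ell Q_0$, where $\ell=\lceil(g-1)/4\rceil$. These classes do have $m\equiv0$, and neither they nor their targets are involved in $\delta_1$. The cancelled pairs have series $ut(1+t)\Delta_2$. This proves Theorem B. ∎

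*Proof of Corollary D.* Let $p\ge g+2$. Then every $s(N)$ is 0, no monomial is tight, and $\mathsf E_\infty=(x^{-g}+zx^{1-g})\mathsf Q_0$. Only $f_0,\tilde f_0$ can be nonzero, and they do not depend on $p$.

Since $K_s^-=0$ for large $s$, (2) forces $f_0=\tilde f_0$. So $K_0^+(-x)=f_0$ and all other $K$'s vanish. The first term of Theorem B is thus $\mathsf Q_0$ times a series independent of $p$. Letting $p\to\infty$ identifies this series with $\mathcal P_0$. For $(p,g)=(3,1)$, include $\Delta_2$. ∎

For large $p$ all $\delta_r$ vanish. It follows that, for each $n$,
$$\operatorname{rank}H(\Omega)=\operatorname{rank}\bigoplus_{b,j} H(I_b)\sigma^j\qquad\text{over }\mathbb Z[1/2]. \tag{11}$$

## 6. Odd torsion has exponent $p$

Put $\mathcal O=\mathbb Z_{(p)}$. Let $\beta$ be the Bockstein and $H_\beta$ its cohomology. For a finite free $\mathcal O$-complex, $\dim H_\beta$ of its mod $p$ cohomology is at least the rank of its integral cohomology. Equality holds exactly when the torsion is killed by $p$.

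Our filtered complexes are defined over $\mathcal O$. So $\beta$ acts on both spectral sequences, and it is a derivation for the $R$-action on $E_r$.

The element $y^{[p^{s+1}]}$ has order $p$ modulo decomposables. Hence, after rescaling, $\beta\alpha_{s+1}=\gamma_s$ and $\beta\alpha_0=\beta\gamma_s=0$. So $H_\beta(Q_s)=\Bbbk$, and $H_\beta(R)$ is spanned by the integral classes $1,\alpha_0$. Thus the torsion of $H(C;\mathcal O)$ is killed by $p$, as in [V].

Call a $\beta$-complex graded by $q$ *low* if $H_\beta^q=0$ for $q\ge2$.

**Lemma 6.1.** *In each column, $K$, $E_1$, $E_\infty$ and $\operatorname{im}d_1$ are low. On $E_\infty$, the Bockstein preserves each subspace (1), acting on its factor $Q_s$.*

*Proof.* The submodules $K^{(s)}$ are $\beta$-stable, because they are iterated $\gamma$-power torsion submodules. Filter the free module $K^{(s)}/K^{(s+1)}$ by powers of the augmentation ideal of $Q_s$. The associated graded complex is $Q_s$ tensored with a complex in degrees $q\le1$, so it is low.

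The same argument applies to $E_1$, filtered by $s(N)$. Indeed, by (6) and Lemma 3.1(3), $\gamma_s$ acts locally nilpotently on $\operatorname{Ext}(T_N,\Bbbk)$ when $s(N)>s$.

In $R$, the Bockstein replaces a letter $\alpha_{i+1}$ by two letters of smaller total cost. This raises $b(\mu)$ if the letter lies in the prefix, or if it is the displayed $\alpha_s$ in (1). This proves the claims about $E_\infty$.

It follows that $H_\beta^q(E_2)=0$ for $q\ge3$. If $\operatorname{im}d_1$ is low in column $b$, then $H^q_\beta(\ker d_1)=0$ for $q\geq 3$ in that column. The sequence $0\to\ker d_1\to E_1\to\operatorname{im}d_1\to0$ then shows that $\operatorname{im}d_1$ is low in column $b+1$. Induct on $b$. ∎

**Lemma 6.2.** *Fix a weight, and let $m$ be its value in column $b$.*

1. *$H^d(C/F^b;\mathcal O)$ is killed by $p$ for $d\ge b+1$.*
2. *If $m\le0$, then $H^b(C/F^b;\mathcal O)=0$. If $m>0$, then $H^b(F^b;\Bbbk)=0$ and $H^{b+1}(F^b;\mathcal O)$ is torsion-free. In both cases the torsion of $H^b(C/F^b;\mathcal O)$ and of $H^{b+1}(F^b;\mathcal O)$ is killed by $p$.*
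3. *A $\beta$-cycle in $F^bR$ of degree $d$ lifts to $H^d(F^b;\mathcal O)$ if $d\ge b+1$, or if $d=b$ and $m\le0$.*

*Proof.* (1) The graded pieces of $H(C/F^b;\Bbbk)$ are:

* $E_\infty$, in columns at most $b-3$;
* $E_2/K$, in column $b-2$;
* $E_1$ modulo an extension of $K$ by $\operatorname{im}d_1$, in column $b-1$.

By Lemma 6.1, each has $H_\beta=0$ in total degrees at least $b+1$.

(2) The two vanishing statements hold mod $p$ already on $E_1$, by Lemma 3.1(3). Universal coefficients give the integral statements. Now consider the exact sequence
$$H^b(F^b)\to H^b(C)\to H^b(C/F^b)\to H^{b+1}(F^b)\to H^{b+1}(C).$$
In either case it identifies the two torsion groups with subgroups of $H(C;\mathcal O)$.

(3) The cycle is the reduction of an integral class. The image of that class in $H^d(C/F^b;\mathcal O)$ vanishes mod $p$, so it vanishes by parts 1 and 2. ∎

**Lemma 6.3.** *The torsion of $H^d(I_b;\mathcal O)$ is killed by $p$.*

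*Proof.* There is no torsion for $d\le b$. For $d=b+1$ the torsion is that of $H^{b+1}(F^b)$, because $H^{b+1}(F^{b+2})=0$ and $H^{b+2}(F^{b+2})$ is torsion-free.

Let $d\ge b+2$, and use the exact sequence
$$H^{d-1}(C/F^b)\xrightarrow{\ \delta\ }H^d(I_b)\to H^d(C/F^{b+2}).$$
If $\xi$ is a torsion class in the middle group, Lemma 6.2 gives $p\xi=\delta\psi$ for some $\psi$. The reduction $\bar\psi$ satisfies $\delta\bar\psi=0$. So it lifts to $C/F^{b+2}$, and then by (S) to $C$.

Thus $\bar\psi$ is a $\beta$-cycle in $R/F^bR$, of degree at least $b+1$. By Lemma 6.1 it is the image of $\beta r$ for some $r\in R$. Reduction mod $p$ is injective on $H^{d-1}(C/F^b;\mathcal O)$, by Lemma 6.2(1). So $\psi$ is the image of the integral Bockstein of $r$, and $p\xi=\delta\psi=0$. ∎

**Lemma 6.4.** *Let $M$ be a finite-dimensional $\beta$-complex with a second differential $\delta$, commuting with $\beta$ up to sign, and let $S=\operatorname{im}\delta$. Suppose that the kernel of $H_\beta(S)\to H_\beta(M)$ lies in the image of $\delta:H_\beta(M)\to H_\beta(S)$. Then $\dim H_\beta(H(M,\delta))\le\dim H_\beta(M)$.*

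*Proof.* Let $r_1$ be the rank of $H_\beta(M)\to H_\beta(S)$, and $r_2$ the rank of $H_\beta(S)\to H_\beta(M)$. The long exact sequences give
$$\dim H_\beta(\ker\delta)=\dim H_\beta(M)+\dim H_\beta(S)-2r_1,$$
$$\dim H_\beta(H(M,\delta))\le\dim H_\beta(\ker\delta)+\dim H_\beta(S)-2r_2 .$$
By hypothesis, $r_1+r_2\ge\dim H_\beta(S)$. ∎

We check this hypothesis for $\delta_1$ and $\delta_2$, omitting the powers of $\sigma$.

**The differential $\delta_1$.** Its image $S$ is $\alpha_0$ times the span of the tight monomials. By Lemma 6.1, $H_\beta(S)$ in column $b$ is spanned by two kinds of classes, which lie in different degrees.

*First kind: $\alpha_0\pi\gamma_s$, where $\pi\tau_s$ is a prefix of length $b$ and cost $g$.* The cycle $\beta(\pi\alpha_{s+1})$ lies in $F^bR$. It equals $\pm\pi\gamma_s$ plus monomials that are not tight. By Lemma 6.2(3) it gives a $\beta$-cycle of $H(I_b;\Bbbk)$, and $\delta_1$ maps this to a unit multiple of our class.

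*Second kind: $\alpha_0r$, where $r\in Q_0$ is any element of degree $b$ and cost $g$.* Here $r$ has $m=0$. If $\beta r=0$, Lemma 6.2(3) applies again.

If $\beta r\ne0$, we show that $\alpha_0r$ is not a $\beta$-boundary in $H(I_{b-1};\Bbbk)$. Otherwise its image in $H^{b+1}(C/F^{b+1};\Bbbk)$ would be the reduction of a torsion class. Its weight in column $b+1$ is $m=1$. By Lemma 6.2(2), that torsion class comes from $H^{b+1}(C;\mathcal O)$, and $H^{b+1}(C;\Bbbk)\to H^{b+1}(C/F^{b+1};\Bbbk)$ is injective. So $\alpha_0r$ would be the reduction of an integral class, contradicting $\alpha_0\beta r\ne0$.

**The differential $\delta_2$.** When it is nonzero, its image is $\gamma_0^{\ell+1}Q_0$, whose $H_\beta$ is spanned by $\gamma_0^{\ell+1}$. This class is the image of the $\beta$-cycle $\alpha_0\gamma_0^\ell\in F^bR$, where $b=(g+1)/2$. That cycle has degree $b+1$, or degree $b$ and $m=0$. So it lifts by Lemma 6.2(3).

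**Conclusion.** By Lemmas 6.4 and 6.3 and equation (11), for each $n$,
$$\dim H_\beta(H(\Omega;\Bbbk))\le\dim H_\beta(\mathcal E_\infty)\le\dim H_\beta(\mathcal E_1)=\operatorname{rank}H(\Omega).$$
This proves Theorem A for odd $p$. ∎

## 7. The prime 2

Work over $\mathbb Z_{(2)}$. Put $y_i=y^{[2^i]}$, so that $y_i^2=c_iy_{i+1}$ with $c_i$ twice a unit. We use Tate's resolution [Ta]
$$\mathbb P=\Gamma\otimes\bigotimes_{i\ge0}\Lambda[\xi_i]\otimes\Gamma[\zeta_i],\qquad d\xi_i=y_i,\qquad d\zeta_i=y_i\xi_i-c_i\xi_{i+1}.$$
Modulo 2 it is the tensor product of the periodic resolutions over the rings $\mathbb F_2[y_i]/y_i^2$.

Index its basis by partitions into powers of 2: the element $e_\lambda=\prod\xi_i^{\varepsilon_i}\zeta_i^{[k_i]}$ corresponds to the partition with $2k_i+\varepsilon_i$ parts equal to $2^i$.

### Reduction to multiplication by $\omega$

**Lemma 7.1.** *For $a\ge1$, the summands $\mathbb Z/2^{a+1}$ of $H(\mathcal N\otimes_\Gamma\mathbb P)$ correspond, preserving degrees, to the summands $\mathbb Z/2^a$ of the cokernel of $\omega$ on $(\ker D\oplus v\operatorname{coker}D)\otimes\Gamma[e]$.*

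*Proof.* The differential of $\mathcal N\otimes_\Gamma\mathbb P$ has the form $2\partial'$. By Smith normal form, its summands $\mathbb Z/2^{a+1}$ correspond to the summands $\mathbb Z/2^a$ for $\partial'$.

Consider the subcomplex $\mathcal N\otimes\Lambda[\xi_0]$ for $\partial'$. Reduce the quotient mod 2 and filter it by $|\lambda|$. The graded differential is $vD+\sum\xi_{i+1}\,\partial/\partial\zeta_i$. Each $\Lambda[\xi_{i+1}]\otimes\Gamma[\zeta_i]$ is acyclic in positive degrees, so the quotient is acyclic. We may therefore replace the complex by this subcomplex, which is the cone of $\omega+ve$ on $(\mathcal N,-vD)$.

The homology of $(\mathcal N,-vD)$ is the free module $(\ker D\oplus v\operatorname{coker}D)\otimes\Gamma[e]$. So we may take the cone on homology instead.

Since $X$ resolves $\mathbb Z$, the map induced by $ve$ is nonzero only on the elements $1\cdot e^{[j]}$. The corresponding direct summand of the cone is
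$$\mathbb Ze^{[j]}\longrightarrow\Lambda^2e^{[j]}\oplus\mathbb Z\,ve^{[j+1]}.$$
As $\omega$ is a primitive vector of $\Lambda^2$, its cokernel is torsion-free with or without the term $ve$. ∎

Grade $\Lambda^i\otimes(\text{exponent }b)\subset X_b$ by $r=i+b$, which $D$ preserves. Let $\Gamma$ act on $X$ by $y^{[k]}\mapsto\omega^{[k]}$. Put $J_b=\operatorname{coker}(X_{b+1}\to X_b)$, so that $J_0=\mathbb Z$. There are exact sequences
$$0\to J_{b+1}\to X_b\to J_b\to0. \tag{12}$$
For $b\ge1$, the module $J_b$ has rank $\rho_b(r)$ in degree $r$. Moreover
$$\ker D=\Lambda\oplus\bigoplus_{b\ge2}J_b,\qquad\operatorname{coker}D=\mathbb Z\oplus\bigoplus_{b\ge1}J_b .$$

Apply Poincaré duality and universal coefficients. Torsion of degree $r$ in the cokernel of $\omega$, multiplied by $e^{[j]}$, contributes to $H_i(B_n)$ as follows.

| Module | $n$ | $i$ |
|---|---|---|
| $\Lambda$ | $r+j$ | $r-1$ |
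| $vJ_b$, $b\ge1$ | $r+b+1+j$ | $r+b+1$ |
| $J_b\subset X_{b-1}$, $b\ge2$ | $r+b-1+j$ | $r+b-2$ |

So Theorem C follows once we show that this torsion is $G_{0,r}$ for $\Lambda$ and $G_{b,r}$ for $J_b$.

### Reduction to syzygies of $\mathbb Z$

For a free graded $\Gamma$-module $L$, the relation $y\cdot y^{[k-1]}=k\,y^{[k]}$ shows that the torsion of $L/yL$ in degree $r$ is
$$\sum_{k\ge1}(\operatorname{rank}L_{r-2k}-\operatorname{rank}L_{r-2k-2})[k]. \tag{13}$$
For a general $\mathbb Z_{(2)}$-free module $L$, call the true torsion minus (13) the *defect*. The defect is unchanged by adding free modules, and it depends only on degrees at most $r$.

Write $L\sim L'$ *through degree $r$* if the two modules become isomorphic after adding free modules and discarding higher degrees. By Schanuel's lemma, the syzygy operator $\operatorname{Syz}$ respects this relation. By the horseshoe lemma, if $0\to L'\to L\to L''\to0$ is exact and $\operatorname{Syz}^kL\sim0$, then $\operatorname{Syz}^kL'\sim\operatorname{Syz}^{k+1}L''$.

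The module $\Lambda/2$ is filtered by Weyl modules. The Weyl module of highest weight $k$ is cyclic over $\Gamma$, with relations in weights $m\ge k+2$. So the $q$th term of the minimal resolution of $\Lambda$ is generated in weights $m\ge2q$, first for $q=1$ and then by minimality for all $q\ge1$. Also $\Lambda$ is self-dual. Therefore
$$\operatorname{Syz}^kX_i\sim0\ \text{ through degree }g+i+2k+1,$$
$$\operatorname{Syz}^kX_i^*\sim0\ \text{ through degree }-g-i+2k+1.$$

Applying this to (12) and its dual gives, for $b\ge1$,
$$J_b\sim\operatorname{Syz}J_{b-1}\sim\cdots\sim\operatorname{Syz}^b\mathbb Z\quad\text{through degree }g+b,$$
$$J_b^*\sim\operatorname{Syz}J_{b+1}^*\sim\operatorname{Syz}^2J^*_{b+2}\sim\cdots\sim0\quad\text{through degree }1-g-b.$$
The last step holds because the minimal $\operatorname{Syz}^kJ_{b+k}^*$ lies in degrees at least $k-2g-b$. Likewise $\Lambda\sim0$ through degree $g$, and $\Lambda^*\sim0$ through degree $1-g$.

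A matrix and its transpose have isomorphic cokernel torsion. So (13), applied to the dual module in degree $2-r$, gives $G_{b,r}$ for $r>g+b$. For $r\le g+b$, it remains to prove the following lemma.

**Lemma 7.2.** *For $b\ge1$, the defect of $S=\mathbb P_b/d\mathbb P_{b+1}=\operatorname{Syz}^b\mathbb Z$ in degree $r$ is $\epsilon_{b,r}$.*

*Proof.* Consider the elements $y^{[k]}e_\lambda$, where $\lambda$ has $b$ parts, with largest part $M$, and $0\le k<M$. These form a $\mathbb Z_{(2)}$-basis of $S$.

To see this, work mod 2 and decompose the tensor product of periodic resolutions according to the last factor not equal to 1. The reduced complex of that factor is a sum of pairs $e_n\mapsto y_ie_{n-1}$. So the elements having some $e_n$, $n\geq1$, in that factor form a basis modulo boundaries. These are the listed elements. Since $S$ is $\mathbb Z_{(2)}$-free, Nakayama's lemma finishes the check.

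The relations of $S/yS$ are therefore
$$k\,y^{[k]}e_\lambda=0\quad(0<k<M),\qquad M\,y^{[M]}e_\lambda=0 .$$
To rewrite the last one, let $\lambda^+$ be $\lambda$ with an extra part $M$. In $S$,
$$0=de_{\lambda^+}=\pm y^{[M]}e_\lambda+\sum_{2^i\in\lambda,\ 2^i<M}\pm y_i\,e_{\lambda^+\setminus 2^i}+2v_\lambda ,$$
where $v_\lambda$ is a combination of elements $e_{\lambda'}$, with $\lambda'$ obtained from $\lambda^+$ by merging two equal parts.

The middle terms are basis elements that the first relations already make $M$-torsion. So the last relation is equivalent to $2Mv_\lambda=0$.

Exactly one term of $v_\lambda$ has a partition whose largest part is not repeated. It is $\lambda$ with one part $M$ doubled, and its coefficient is a unit. This term determines $\lambda$, so the $v_\lambda$ are part of a basis of the span of the $e_{\lambda'}$.

Put $k=r/2-|\lambda|$. We have shown that $\lambda$ contributes $[k]$ to the torsion if $0<k<M$, contributes $[2M]$ if $k=M$, and contributes nothing otherwise. Its contribution to (13) is $[k]-[k-M]$, with terms of nonpositive argument omitted. The difference, summed over $\lambda$, is $\epsilon_{b,r}$. ∎

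This proves Theorem C.

**The 2-primary part of Theorem A.** The function $\rho_b$ is supported in $b\le r\le2g+b$. So the sums over $k$ in $G_{b,r}$ involve only $k\le(g+1)/2$.

The same bound holds in $\epsilon_{b,r}$. There $k\le r/2-b\le g/2$. If $k=M$, then $2M+b-1\le r/2\le(g+b)/2$, so $2M\le(g+1)/2$. By Theorem C, every cyclic 2-primary summand has order at most $g+1$.

Conversely, if $2^{a+1}\le g+1$ and $a\ge1$, then $[2^a]$ occurs in $G_{0,g+1}$. So $H_g(B_n(\Sigma_g))$ contains a summand $\mathbb Z/2^{a+1}$ for all $n\ge g+1$. For $g\le2$, sharpness follows from the classical $H_1(B_n(\Sigma_g))=\mathbb Z^{2g}\oplus\mathbb Z/2$ for $n\ge2$. ∎
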